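# Strong approximation of multiparameter partial sums at the optimal logarithmic exponent, and some statistical implications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the logarithmic exponent of the best coupling between the rectangular partial sums of a skewed i.i.d. array on $\{1,\dots,n\}^d$ and the Brownian sheet. If the summands have an exponential moment and a nonzero third moment, the optimal uniform error is $(\log n)^{(d+1)/2}$, up to powers of $\log\log n$, in every dimension $d\ge2$. The coupling is obtained by transporting the law of the array along a path driven by multiscale Gaussian shifts. The lower bound holds with high probability for every coupling. Its proof replaces the usual Riesz product by the matching polynomial of a randomly weighted hypergraph, which we show to be bounded in $L^1$. As an application, we obtain Gaussian approximations of kernel estimators and scan statistics on a grid, simultaneously over all locations and anisotropic scales.

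## 1 Introduction

Many procedures for the analysis of images and other gridded data are based on sums of the observations over rectangles. Their calibration becomes much easier once these sums have been replaced, on the same probability space, by increments of a Gaussian field. The accuracy of this replacement determines the range of scales on which the Gaussian model may be used.

For one parameter, Komlós, Major and Tusnády [10] showed that a random walk with an exponential moment can be kept within $O(\log n)$ of a Brownian motion. This order is optimal. For several parameters, much less is known. Rio [14] obtained the error $n^{(d-1)/2}$, up to logarithms, for Vapnik–Chervonenkis classes of sets satisfying a boundary condition. That power is sharp for balls, but rectangles are expected to allow a logarithmic error. For arrays, we are not aware of an earlier polylogarithmic upper bound in dimension $d\ge3$, nor of a lower bound exceeding $\log n$ in any dimension.

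The parallel problem for the uniform empirical process, measured in counts, has received more attention. Tusnády [17] obtained $(\log n)^2$ in the plane, and Beck [2] proved the lower bound $(\log n)^{(d-1)/2}$. Castelle [7] conjectured the order $(\log n)^{(d+1)/2}$. Huang, Lin, Wang and Pang [9] recently showed that positivity of the empirical measure forces an error of at least $(\log n)^{d-3/2}$, which rules this out for $d\ge5$. We prove that $(d+1)/2$ is the correct exponent for partial sums of skewed arrays.

### 1.1 Basic framework and main results

Fix $d\ge2$ and let $\Lambda=\{1,\dots,n\}^d$. For an array $x$, write
$$\mathcal Ix(t):=\sum_{i\le t}x_i ,$$
where the inequality is coordinatewise. Let $X=(X_i)$ be i.i.d. with law $\nu$, mean zero, variance one and third moment $\kappa$. Let $G=(G_i)$ be i.i.d. standard normal, so that $\mathcal IG$ is a Brownian sheet observed at the integer points. Given a coupling of $X$ and $G$, the object of interest is
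$$\Delta_n:=\max_{t\in\Lambda}|\mathcal IX(t)-\mathcal IG(t)|.$$
Taking the maximum over all axis-parallel boxes changes $\Delta_n$ by a factor of at most $2^d$.

**Main results.** Under an exponential moment condition, Theorem 5 provides a coupling for which, with high probability,
$$\Delta_n\le C_1|\kappa|(\log n)^{\frac{d+1}2}+C_2(\log n)^{\frac32}(\log\log n)^{2d-2}.$$
Theorem 7 shows that, if $\kappa\neq0$, every coupling satisfies, with high probability,
$$\Delta_n\ge c\,|\kappa|\,(\log n)^{\frac{d+1}2}(\log\log n)^{-\frac{d+2}2}.$$
Corollary 8 gives the almost sure version for infinite arrays. These results settle the exponent of $\log n$. They do not determine the power of $\log\log n$.

### 1.2 Structure and techniques: an overview

**The origin of the exponent.** A skewed sum stays at Wasserstein distance at least of order $|\kappa|$ from the corresponding normal variable, however many terms it has; see Rio [15]. There are about $J^d$ dyadic shapes of boxes, where $J\approx\log n$, and each contributes an error of this size. By the Bohnenblust–Hille inequality [5], a $d$-linear form with $J^d$ coefficients of modulus one has supremum at least of order $J^{(d+1)/2}$. This is only a heuristic, since the errors depend on the position of the box and a coupling may arrange cancellations between scales.

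**Transport by Gaussian shifts.** Bounding a transport distance by integrating a velocity field goes back to Otto and Villani [12]. The method was combined with Stein's method in [11], and with Hermite expansions of Gaussian shifts by Bonis [6]. In Section 2, we split the shift caused by one summand into scales and apply these in order of decreasing volume. This makes the velocity local.

**Creating a Gaussian component.** Shifts can only be absorbed where Gaussian noise is present. In Section 3, we therefore first run Lindeberg's replacement through the sites in lexicographic order. Each summand is exchanged for a Gaussian plus a Poisson variable with the same first three moments, and the sites already treated supply the noise. In a second step, all Poisson variables are removed simultaneously. The third moment enters only here, through a Gaussian quadratic form.

**A Riesz product without coincidences.** Lower bounds in the supremum norm are traditionally obtained from Riesz products. In higher dimensions, the main obstacle is that Haar functions may share a level in some coordinate [3]. Recent work on small deviations of the Brownian sheet [4] and on Tusnády's problem [18] obtains sharp bounds despite this obstacle. Our problem involves boxes of all volumes at once. In Section 4, we delete from the expanded product every term containing a coincidence. What remains is a hypergraph version of the matching polynomial of Heilmann and Lieb [8]. It need not be positive, but for random weights its $L^1$ norm is bounded.

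### 1.3 Statistical applications

A bound on $\Delta_n$ controls all weighted sums whose weights are products of functions of bounded variation. Section 5 records the consequences for kernel regression and scan statistics. One coupling serves all locations and bandwidths, including bandwidths selected from the data.

## 2 Couplings from multiscale Gaussian shifts

For $p\ge2$ and an integrable random variable $\zeta$, set
$$\|\zeta\|_*:=\inf\big\{\|\zeta'\|_p+e^p\|\zeta''\|_1:\ \zeta=\zeta'+\zeta''\big\}.$$
This norm is equivalent to the $L^1$ norm and thus obeys Minkowski's integral inequality. Conditional expectation is a contraction for it, so it depends only on the law of $\zeta$. Markov's inequality, applied to both parts, gives
$$\mathbb P(|\zeta|>3\|\zeta\|_*)\le2e^{-p}.\tag{1}$$

**Lemma 1.** *Let $(\mu_\theta)_{\theta\in[0,1]}$ be a weakly continuous family of laws on $\mathbb R^\Lambda$. Let $(Y_\theta,V_\theta)$ be pairs of random vectors, with laws measurable in $\theta$, such that $\operatorname{Law}(Y_\theta)\le2\mu_\theta$ and $\int_0^1\mathbb E|V_\theta|\,d\theta<\infty$. Suppose that*
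$$\frac{d}{d\theta}\int F\,d\mu_\theta=\mathbb E\langle\nabla F(Y_\theta),V_\theta\rangle,\qquad F\in C_c^\infty(\mathbb R^\Lambda).$$
*Then there is a coupling $(U_0,U_1)$ of $\mu_0$ and $\mu_1$ with*
$$\|U_1(t)-U_0(t)\|_*\le2\int_0^1\|V_\theta(t)\|_*\,d\theta,\qquad t\in\Lambda.$$

*Proof.* Let $\varrho_\theta\le2$ be the density of $\operatorname{Law}(Y_\theta)$ with respect to $\mu_\theta$. Then $(\mu_\theta)$ solves the continuity equation with velocity $v_\theta(y)=\varrho_\theta(y)\mathbb E[V_\theta\mid Y_\theta=y]$. By the superposition principle (A1) in Appendix A, there is a process with $U_\theta\sim\mu_\theta$ and $U_1-U_0=\int_0^1v_\theta(U_\theta)\,d\theta$.

For each $q\ge1$, the map $\zeta\mapsto\varrho_\theta\,\mathbb E[\zeta\mid Y_\theta=\cdot\,]$ has norm at most $2$ from $L^q(\mathbb P)$ to $L^q(\mu_\theta)$. Taking $q=1$ and $q=p$ gives $\|v_\theta(U_\theta)(t)\|_*\le2\|V_\theta(t)\|_*$. Minkowski's inequality completes the proof. ∎

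Now let $n=2^\ell$. We use two decompositions of a unit mass. For $i\in\{1,\dots,n\}$, let $e_{0,i}=\delta_i$ and $e_{\ell+1,i}=0$. For $1\le j\le\ell$, let $e_{j,i}$ be the uniform probability vector on

- $\{i+2^{j-1},\dots,i+2^j-1\}$, in the *forward system*;
- the dyadic block of length $2^j$ containing $i$, in the *Haar system*.

Entries beyond $n$ are discarded. Put $\psi_{j,i}=e_{j,i}-e_{j+1,i}$. For $i\in\Lambda$ and $r\in\{0,\dots,\ell\}^d$, put $\psi_{r,i}=\bigotimes_a\psi_{r_a,i_a}$ and $|r|=\sum_ar_a$. Both systems satisfy
$$\sum_r\psi_{r,i}=\delta_i,\qquad\|\psi_{r,i}\|_{\ell^2}\le C_d2^{-|r|/2},\qquad|\mathcal I\psi_{r,i}(t)|\le\prod_{a=1}^d\mathbf 1\{|t_a-i_a|<2^{r_a+1}\}.\tag{2}$$
For $0\le k\le d\ell$, define $c_{i,k}:=\sum_{|r|=k}\mathcal I\psi_{r,i}$. By (2),
$$\sum_{i\in\Lambda}|c_{i,k}(t)|\le m_k:=C_d(k+1)^{d-1}2^k,\qquad t\in\Lambda.\tag{3}$$

Fix an integer $k_0\ge4d$, and let $Z=(Z(t))_{t\in\Lambda}$ be i.i.d. $N(0,4^{k_0})$. Consider $Y=\mathcal I\xi+Z$, where the entries of $\xi$ are independent of each other and of $Z$. We call a site $i$ *admissible* if $\xi$ contains an independent summand $\gamma W_j$ at every site $j$ in the support of some $\psi_{r,i}$ with $|r|>k_0$. Here the $W_j$ are standard normal and $\gamma^2\ge1/2$.

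For admissible $i$ and $u\in[0,1]$, define
$$\phi_{r,i}:=\begin{cases}\gamma^{-1}\langle W,\psi_{r,i}\rangle,&|r|>k_0,\\ 4^{-k_0}\langle Z,\mathcal I\psi_{r,i}\rangle,&|r|\le k_0,\end{cases}\qquad\Phi_{i,k,u}:=\sum_{|r|>k}\phi_{r,i}+u\sum_{|r|=k}\phi_{r,i}.$$
For a centred Gaussian variable $\Phi$, write $\mathcal E(\Phi)=\exp(\Phi-\frac12\operatorname{Var}\Phi)$.

**Lemma 2.** *Let $i$ be admissible. The standard deviation of $\Phi_{i,k,u}$ is at most*
$$s_k:=C_d\,(k\vee k_0)^{d-1}2^{-(k\vee k_0)/2}.$$
*For $F\in C_c^\infty(\mathbb R^\Lambda)$ and $x\in\mathbb R$,*
$$\mathbb EF(Y+x\mathcal I\delta_i)=\mathbb E\big[F(Y)\,\mathcal E(x\Phi_{i,0,1})\big],\tag{4}$$
$$\mathbb EF(Y+x\mathcal I\delta_i)-\mathbb EF(Y)=\sum_k\int_0^1\mathbb E\big[\langle\nabla F(Y),c_{i,k}\rangle\,x\,\mathcal E(x\Phi_{i,k,u})\big]du,\tag{5}$$
$$\tfrac12\,\mathbb E\,\partial^2_{\mathcal I\delta_i}F(Y)=\sum_k\int_0^1\mathbb E\big[\langle\nabla F(Y),c_{i,k}\rangle\,\Phi_{i,k,u}\big]du.\tag{6}$$

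*Proof.* By (2), the standard deviation of $\phi_{r,i}$ is at most $C_d\min(2^{-|r|/2},2^{|r|/2-k_0})$. Summing over $|r|\ge k$ proves the first claim.

The covariance of $\Phi_{i,k,u}$ with the Gaussian part of $Y$ is the vector $b_{k,u}=\sum_{k'>k}c_{i,k'}+uc_{i,k}$. The Cameron–Martin formula and Gaussian integration by parts give, for $f\in C_c^\infty$,
$$\mathbb Ef(Y+xb_{k,u})=\mathbb E[f(Y)\mathcal E(x\Phi_{i,k,u})],\qquad\mathbb E\,\partial_{b_{k,u}}f(Y)=\mathbb E[f(Y)\Phi_{i,k,u}].$$
Since $b_{0,1}=\mathcal I\delta_i$, this proves (4). The points $b_{k,u}$ form a polygonal path from $0$ to $\mathcal I\delta_i$. Differentiate $b\mapsto\mathbb EF(Y+xb)$ and $b\mapsto\frac12\mathbb E\,\partial_b^2F(Y)$ along this path, and apply the two formulas to $f=\langle\nabla F,c_{i,k}\rangle$. This yields (5) and (6). ∎

## 3 Strong approximation of rectangular partial sums

**Assumption A.** There is $\beta>0$ with $\int e^{2\beta|x|}\,\nu(dx)<\infty$.

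Fix $A>0$, let $n=2^\ell$ be large, and put $p=(A+d+1)\log n$. In this section and in Appendix B, the symbol $\lesssim$ hides constants depending on $d$, $A$ and $\nu$.

Choose $k_0\ge4d$ minimal such that
$$p\,s_{k_0}^2\le\min(1,\beta^2/24).\tag{7}$$
Then $s_k\le s_{k_0}$ for all $k$, $k_0\lesssim\log p$, and $2^{k_0}\lesssim p(\log p)^{2d-2}$. Put $\omega_n:=k_0^{d-1}2^{k_0}$. The terms $m_ks_k^3$ decay geometrically, up to polynomial factors, as $k$ moves away from $k_0$. Hence
$$\sum_{k\le k_0}m_k+\sum_km_k(ps_k^2)^{3/2}\lesssim\omega_n\lesssim p(\log p)^{3d-3}.\tag{8}$$

If $\kappa\ne0$, set $\alpha=2\kappa$ and let $\nu'$ be the law of $2^{-1/2}W+\alpha(N-\mathbb EN)$. Here $W$ is standard normal, and $N$ is an independent Poisson variable with mean $1/(2\alpha^2)$. If $\kappa=0$, let $\nu'=N(0,1)$. In either case, $\nu$ and $\nu'$ have the same first three moments. Let $X'$ be an i.i.d. array with law $\nu'$.

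In the next two propositions, which are proved in Appendix B, $Z$ is independent of the array to which it is added.

**Proposition 3.** *Under Assumption A, the laws of $\mathcal IX+Z$ and $\mathcal IX'+Z$ admit a coupling $(U_0,U_1)$ with*
$$\max_{t\in\Lambda}\|U_1(t)-U_0(t)\|_*\lesssim\omega_n.$$

**Proposition 4.** *The laws of $\mathcal IX'+Z$ and $\mathcal IG+Z$ admit a coupling $(U_1,U_2)$ with*
$$\max_{t\in\Lambda}\|U_2(t)-U_1(t)\|_*\le C_d|\kappa|\big(\sqrt{p\ell^d}+p\big)+O(\omega_n).$$

**Theorem 5.** *Grant Assumption A, and let $A>0$. There are constants $C_1=C_1(d,A)$ and $C_2=C_2(d,A,\nu)$ such that, for all sufficiently large $n$, some coupling of $X$ and $G$ satisfies*
$$\mathbb P(\Delta_n>\tau_n)\le n^{-A},\qquad\tau_n:=C_1|\kappa|(\log n)^{\frac{d+1}2}+C_2(\log n)^{\frac32}(\log\log n)^{2d-2}.$$

*Proof.* By passing to a larger cube, we may assume $n=2^\ell$. Glue the two couplings together. Using regular conditional distributions, realise $U_0=\mathcal IX+Z$ and $U_2=\mathcal IG+Z'$, where $Z'$ has the law of $Z$. Then
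$$\mathcal IX-\mathcal IG=U_0-U_2+Z'-Z.$$
We have $\|Z(t)\|_*\le\|Z(t)\|_p\lesssim\sqrt p\,2^{k_0}\lesssim p^{3/2}(\log p)^{2d-2}$, and the last expression also dominates $\omega_n$. The claim follows from (1) and a union bound over the $n^d$ sites. ∎

For $d\ge3$ and $\kappa\ne0$, the second term of $\tau_n$ is negligible. For $\kappa=0$, the theorem gives the exponent $3/2$ in every dimension, and we make no claim of optimality in that case.

## 4 Matching polynomials and the lower bound

Let $[J]=\{1,\dots,J\}$, and let $\mathcal V$ be the disjoint union of $d$ copies of $[J]$. We regard $r\in[J]^d$ as an edge containing one vertex from each copy. A *matching* is a possibly empty set of pairwise disjoint edges. Thus any two of its elements differ in every coordinate. Given weights $(B_r)$ and $U\subset\mathcal V$, define
$$M(U):=\sum_{S\text{ matching in }U}\ \prod_{r\in S}sB_r,\qquad s:=\frac{(4dJ)^{-(d-1)/2}}{\sqrt{96\log J}}.\tag{9}$$

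**Proposition 6.** *Let the $B_r$ be independent and centred, with $|B_r|\le1$. If $J\ge J_0(d)$, then $\mathbb E|M(U)|\le2$ for every $U\subset\mathcal V$.*

*Proof.* We consider all deletions of vertices at once. Let $\mathbf M(U)=(M(U\setminus a))_a$, where $a$ ranges over all finite sequences of vertices, with repetitions allowed. Equip such vectors with the Hilbert norm for which
$$N(U)^2:=\|\mathbf M(U)\|^2=\sum_{k\ge0}(4|\mathcal V|)^{-k}\sum_{a\in\mathcal V^k}M(U\setminus a)^2 .$$
Splitting off the first entry of $a$ gives
$$N(U)^2=M(U)^2+\frac1{4|\mathcal V|}\sum_{v\in\mathcal V}N(U\setminus v)^2.\tag{10}$$
Set
$$D_v(U):=\|\mathbf M(U)-\mathbf M(U\setminus v)\|,\qquad\rho_v(U):=\big(D_v(U)-\tfrac14N(U\setminus v)\big)_+ .$$

*Deleting one vertex.* Sorting matchings by their edge through $v$, we obtain
$$\mathbf M(U)-\mathbf M(U\setminus v)=\sum_{r\ni v,\ r\subset U}sB_r\,\mathbf x_r,\qquad\mathbf x_r=\big(\mathbf 1\{a\cap r=\emptyset\}\,M(U\setminus(a\cup r))\big)_a.\tag{11}$$
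Neither $\mathbf x_r$ nor $N(U\setminus v)$ involves an edge through $v$. Moreover, $\|\mathbf x_r\|\le N(U\setminus r)$. Applying (10) $d-1$ times therefore yields
$$\sum_rs^2\|\mathbf x_r\|^2\le s^2(4|\mathcal V|)^{d-1}N(U\setminus v)^2=\frac{N(U\setminus v)^2}{96\log J}.$$
Condition on the weights of the edges avoiding $v$. By (A2), the event $D_v(U)>xN(U\setminus v)$ then has probability at most $2J^{-48x^2}$. Integration over $x\ge1/4$ gives
$$\mathbb E\rho_v(U)\le J^{-3}\bar N,\qquad\bar N:=\max_U\mathbb EN(U)<\infty.\tag{12}$$

*Comparing $N$ with $|M|$.* We have $N(U\setminus v)\le N(U)+D_v(U)$. Inserting this into (10) and into the definition of $\rho_v$ gives, respectively,
$$N(U)\le2|M(U)|+\max_vD_v(U),\qquad D_v(U)\le\tfrac13N(U)+\tfrac43\rho_v(U).$$
Consequently,
$$N(U)\le3|M(U)|+2\sum_v\rho_v(U).\tag{13}$$

*Changes of sign.* Let $z=M(U)-M(U\setminus v)$. By (13), applied to $U\setminus v$,
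$$|z|\le D_v(U)\le\tfrac34|M(U\setminus v)|+\tfrac12\sum_w\rho_w(U\setminus v)+\rho_v(U).$$
By (11), $z$ is centred given $M(U\setminus v)$. The inequality $|y+z|\le|y|+z\operatorname{sgn}y+2(|z|-|y|)_+$ and (12) thus imply
$$\mathbb E|M(U)|\le\mathbb E|M(U\setminus v)|+(|\mathcal V|+2)J^{-3}\bar N.$$
Put $\bar M=\max_U\mathbb E|M(U)|$. Starting from $M(\emptyset)=1$ and adding at most $dJ$ vertices, we get $\bar M\le1+C_d\bar N/J$. On the other hand, (12) and (13) give $\bar N\le3\bar M+2d\bar N/J^2$. For large $J$, these two inequalities force $\bar M\le2$. ∎

In Appendix C, we use $M$ as a test function for the coupling error and deduce the following result.

**Theorem 7.** *Suppose that $\nu$ has a finite fourth moment and that $\kappa\ne0$. There are constants $c,C>0$, depending only on $d$, such that for $n\ge n_0(d,\nu)$ every coupling of $X$ and $G$ satisfies*
$$\mathbb P\Big(\Delta_n\ge c\,|\kappa|\,\frac{(\log n)^{(d+1)/2}}{(\log\log n)^{(d+2)/2}}\Big)\ge1-\frac Cn.$$

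**Corollary 8.** *Grant Assumption A, and let $\kappa\neq0$. Every coupling of the infinite arrays $(X_i)_{i\in\mathbb N^d}$ and $(G_i)_{i\in\mathbb N^d}$ satisfies*
$$\liminf_{n\to\infty}\frac{\log\Delta_n}{\log\log n}\ge\frac{d+1}2\quad\text{a.s.}$$
*There is a coupling with $\Delta_n=O(\tau_n)$ a.s. For this coupling, the ratio converges to $(d+1)/2$ a.s.*

*Proof.* For the first claim, apply Theorem 7 and the Borel–Cantelli lemma along $n=2^k$, and use that $\Delta_n$ is nondecreasing.

For the second, let $n_k=2^{2^k}$. The difference of the cubes with sides $n_{k+1}$ and $n_k$ is a union of $2^d-1$ boxes. On these boxes, use independent translated restrictions of the coupling of Theorem 5 for $n_{k+1}$, with $A=1$. Couple the finitely many initial sites arbitrarily. Almost surely, the error in the $k$-th shell is $O(\tau_{n_{k+1}})$. These bounds grow geometrically in $k$, and $\log n_{k+1}\le2\log n$ for $n>n_k$. Summing over the shells proves the claim. ∎

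## 5 Statistical applications

Suppose that we observe $f(i/n)+X_i$, $i\in\Lambda$. For a kernel $K\colon\mathbb R\to\mathbb R$ of bounded variation and bandwidths $h=(h_1,\dots,h_d)$, consider
$$\hat f^X_h(x)=\frac1{n^dh_1\cdots h_d}\sum_{i\in\Lambda}\big(f(i/n)+X_i\big)\prod_{a=1}^dK\Big(\frac{x_a-i_a/n}{h_a}\Big).$$
Let $\mathcal S_v^X=\max_B|B|^{-1/2}|\sum_{i\in B}X_i|$ be the scan statistic over all boxes $B\subset\Lambda$ with at least $v$ sites. Define $\hat f_h^G$ and $\mathcal S_v^G$ in the same way.

**Corollary 9.** *For the coupling of Theorem 5, with probability at least $1-n^{-A}$, simultaneously for all $x$, $h$ and $v$,*
$$|\hat f_h^X(x)-\hat f_h^G(x)|\le\frac{(\|K\|_\infty+\operatorname{TV}(K))^d\,\tau_n}{n^dh_1\cdots h_d},\qquad|\mathcal S_v^X-\mathcal S_v^G|\le\frac{2^d\tau_n}{\sqrt v}.$$

*Proof.* Work on the event $\Delta_n\le\tau_n$. The first bound follows by summation by parts in each coordinate, and the second by inclusion–exclusion. ∎

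For $d\ge3$, both errors are $o((\log n)^{-1/2})$ on the standardised scale as soon as the effective sample size, $n^dh_1\cdots h_d$ or $v$, is of larger order than $(\log n)^{d+2}$. No restriction on the aspect ratios is needed.

## Appendix A. Basic auxiliary results

We use three known results.

**(A1) Superposition principle** [1, Theorem 3.4]. Let a weakly continuous family of laws $(\mu_\theta)$ on $\mathbb R^N$ solve $\partial_\theta\mu_\theta+\operatorname{div}(v_\theta\mu_\theta)=0$ in the sense of distributions. Suppose that $v$ is Borel and $\int_0^1\int|v_\theta|\,d\mu_\theta\,d\theta<\infty$. Then there is a random absolutely continuous path with $U_\theta\sim\mu_\theta$ for all $\theta$ and $\dot U_\theta=v_\theta(U_\theta)$ for almost all $\theta$.

**(A2) Hoeffding's inequality in Hilbert space** [13, Theorem 3.5]. If the $B_r$ are independent, centred and bounded by one, and the $\mathbf x_r$ are fixed vectors, then
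$$\mathbb P\Big(\Big\|\sum_rB_r\mathbf x_r\Big\|>x\Big)\le2\exp\Big(-\frac{x^2}{2\sum_r\|\mathbf x_r\|^2}\Big).$$

**(A3) Hanson–Wright inequality** [16]. If $(\Phi_j)$ is a centred Gaussian vector with covariance matrix $\Sigma$ and $|a_j|\le1$, then, for $p\ge2$,
$$\Big\|\sum_ja_j(\Phi_j^2-\mathbb E\Phi_j^2)\Big\|_p\le C\big(\sqrt p\,\|\Sigma\|_{\mathrm{HS}}+p\,\|\Sigma\|_{\mathrm{op}}\big).$$

We also need the following elementary bound, valid for $y\in\mathbb R$ and $\sigma\ge0$:
$$\big|e^{y-\sigma^2/2}-1-y-\tfrac12(y^2-\sigma^2)\big|\le C(|y|+\sigma)^3e^{|y|}.\tag{14}$$
To prove it, apply Taylor's formula on $[0,1]$ to $g(z)=e^{zy-z^2\sigma^2/2}$. We have $g'''(z)=[(y-z\sigma^2)^3-3\sigma^2(y-z\sigma^2)]g(z)$, and $(z\sigma^2)^je^{-z^2\sigma^2/2}\le C\sigma^j$ for $j\le3$.

## Appendix B. Proofs for Section 3

### Proof of Proposition 3

We replace $\nu$ by $\nu'$ one site at a time, in decreasing lexicographic order. When site $i$ is treated, let $\xi$ have law $\nu'$ at the larger sites, law $\nu$ at the smaller ones, and $\xi_i=0$. Put $Y=\mathcal I\xi+Z$.

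We use the forward system. For $r\ne0$, the vector $\psi_{r,i}$ is supported on sites lexicographically larger than $i$. Hence $i$ is admissible.

***The velocity.*** Let $\nu_\theta=(1-\theta)\nu+\theta\nu'$. Let $\mu_\theta$ be the law of $Y+x\mathcal I\delta_i$, where $x\sim\nu_\theta$ is independent of $Y$. Since $\nu_\theta$ has mean zero and variance one, Jensen's inequality gives
$$\int\mathcal E(x\Phi_{i,0,1})\,\nu_\theta(dx)\ge e^{-s_0^2/2}\ge\tfrac12 .$$
By (4), this implies $\operatorname{Law}(Y)\le2\mu_\theta$. By (5), Lemma 1 applies with $Y_\theta=Y$ and
$$V_\theta=V^{(i)}:=\sum_kc_{i,k}\int_0^1q_{i,k,u}\,du,\qquad q_{i,k,u}:=\int x\,\mathcal E(x\Phi_{i,k,u})\,(\nu'-\nu)(dx).$$

***Bounding the weights.*** Write $\Phi=\Phi_{i,k,u}$, $\sigma^2=\operatorname{Var}\Phi$ and $q=q_{i,k,u}$. The matching moments give
$$\int x\big(1+x\Phi+\tfrac12x^2(\Phi^2-\sigma^2)\big)(\nu'-\nu)(dx)=0.$$
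By (14) and Assumption A, we thus have $|q|\lesssim(|\Phi|+\sigma)^3$ on the event $|\Phi|\le\beta$. This part of $q$ has $L^p$ norm $\lesssim(ps_k^2)^{3/2}$.

On the complementary event, the Cameron–Martin formula and (7) yield
$$\mathbb E\big[|q|\mathbf 1\{|\Phi|>\beta\}\big]\le\int|x|\,\mathbb P(|\Phi+x\sigma^2|>\beta)\,(\nu+\nu')(dx)\lesssim e^{-\beta^2/(8\sigma^2)}\le e^{-3p}.$$
Here we split the integral at $|x|=\beta/(2\sigma^2)$, using the Gaussian tail below this point and Assumption A above it. Therefore $\|q\|_*\lesssim(ps_k^2)^{3/2}+e^{-2p}$.

***Summing over the sites.*** Glue the $n^d$ couplings together. For every $t$, (3) and (8) give
$$\|U_1(t)-U_0(t)\|_*\le2\sum_i\|V^{(i)}(t)\|_*\lesssim\sum_{k\le d\ell}m_k\big((ps_k^2)^{3/2}+e^{-2p}\big)\lesssim\omega_n.\qquad∎$$

### Proof of Proposition 4

We may assume $\kappa\ne0$. Let $Y_\theta=\mathcal I\xi^\theta+Z$, where
$$\xi^\theta_j=\gamma W_j+\alpha(N_j-\mathbb EN_j),\qquad\gamma^2=\frac{1+\theta}2,$$
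and the $N_j$ are independent Poisson variables with mean $(1-\theta)/(2\alpha^2)$. The laws $\mu_\theta$ of $Y_\theta$ connect the two laws in the statement. We use the Haar system. Every site is now admissible.

***The velocity.*** Writing $\partial_i=\partial_{\mathcal I\delta_i}$, the Gaussian and Poisson generators give
$$\frac d{d\theta}\mathbb EF(Y_\theta)=\sum_i\mathbb E\Big[\frac14\partial_i^2F(Y_\theta)-\frac{F(Y_\theta+\alpha\mathcal I\delta_i)-F(Y_\theta)-\alpha\,\partial_iF(Y_\theta)}{2\alpha^2}\Big].$$
By (5) and (6), Lemma 1 applies with
$$V_\theta=-\frac1{2\alpha}\sum_{i,k}c_{i,k}\int_0^1\big(\mathcal E(\alpha\Phi_{i,k,u})-1-\alpha\Phi_{i,k,u}\big)du .$$
By (14) and (7), the integrand equals $\frac12\alpha^2(\Phi_{i,k,u}^2-\mathbb E\Phi_{i,k,u}^2)$, up to a remainder of $L^p$ norm $\lesssim(ps_k^2)^{3/2}$. The quadratic term itself has $L^p$ norm $\lesssim ps_k^2\le1$.

By (3) and (8), all remainders together with the quadratic terms for $k\le k_0$ contribute $O(\omega_n)$ to $\|V_\theta(t)\|_p$. What is left is $-\frac\kappa2\int_0^1Q_u\,du$, where
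$$Q_u=\sum_{|r|>k_0}\sum_{i\in I_r}\mathcal I\psi_{r,i}(t)\,\big(\Phi_{i,|r|,u}^2-\mathbb E\Phi_{i,|r|,u}^2\big).$$
Here $I_r$ is the product of the dyadic blocks of lengths $2^{(r_a+1)\wedge\ell}$ containing $t_a$. Indeed, $\mathcal I\psi_{r,i}(t)=0$ for $i\notin I_r$.

***Almost orthogonality of the shapes.*** Let $\Sigma$ be the covariance matrix of the variables $\Phi_{i,|r|,u}$, indexed by the pairs $(r,i)$ occurring in $Q_u$. The kernels $P_\rho(i,i')=\psi_{\rho,i}(i')$ are those of the mutually orthogonal Haar projections. Hence the $(r,r')$ block of $\Sigma$ is
$$\Sigma_{r,r'}=\gamma^{-2}\sum_{|\rho|\ge|r|\vee|r'|}w_\rho\,\big(P_\rho(i,i')\big)_{i\in I_r,\,i'\in I_{r'}},\qquad0\le w_\rho\le1.$$

Consider a single coordinate, in which $r$ and $r'$ have the levels $g\le g'$ and $\rho$ has the level $j$. The kernel is bounded by $2^{-j}$. The block has at most $2^{g+1}$ rows, each with at most $2^{(j\wedge g')+1}$ nonzero entries. Its Hilbert–Schmidt norm is therefore at most $2\cdot2^{(g+j\wedge g')/2-j}$. Moreover,
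$$2^{(g+j\wedge g')/2-j}\cdot2^{\frac38(2j-g-g')}=2^{-(g'-g)/8}\,2^{-|j-g'|/4}.$$
The factor $2^{\frac38(2|\rho|-|r|-|r'|)}$ is at least one on the range of summation. Insert it, multiply over the coordinates, and sum over all $\rho$. This gives
$$\|\Sigma_{r,r'}\|_{\mathrm{HS}}\le C_d\,2^{-\|r-r'\|_1/8}.$$
It follows that $\|\Sigma\|_{\mathrm{HS}}^2\le C_d\ell^d$ and, by Schur's test, that $\|\Sigma\|_{\mathrm{op}}\le C_d$. Now (A3) gives $\|Q_u\|_p\le C_d(\sqrt{p\ell^d}+p)$, and Lemma 1 completes the proof. ∎

## Appendix C. Proofs for Section 4

### Proof of Theorem 7

We construct a statistic $T$ whose means under $X$ and $G$ differ by a multiple of $|\kappa|sJ^d$, while its increments are controlled by the coupling error. In this appendix, $\lesssim$ hides constants depending only on $d$.

Let $J$ be large, let $b=J^{4d}$, and let $s$ be as in (9). We first work on a cube of side $b^{2J}$.

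***A Cantor set of test points.*** Let $\varepsilon_{a,j}$, $a\le d$, $j\le J$, be independent uniform signs, and define the random point $t$ by
$$t_a=\sum_{j=1}^J\mathbf 1\{\varepsilon_{a,j}=1\}\,b^{2J-j}.$$
Write $\mathbb E_t$ for the average over these signs.

In one coordinate, a *node* $I$ of level $j$ is specified by the first $j-1$ signs. Let $z$ be their contribution to $t_a$, and put $w_j=\sum_{j<j'\le J}b^{2J-j'}\le2b^{2J-j-1}$. The function
$$\varphi_I(i):=2\,\mathbb E_t\big[\varepsilon_{a,j}\mathbf 1\{i\le t_a\}\mid I\big]$$
takes values in $[0,1]$ and vanishes outside $(z,\,z+b^{2J-j}+w_j]$. It equals one on the *gap* $(z+w_j,\,z+b^{2J-j}]$. The gaps of the strict ancestors of $I$ do not meet its support.

A *cell* $R$ of shape $r\in[J]^d$ is a product of nodes of levels $r_1,\dots,r_d$. Let $\pi_R$ be its probability, so that $\sum_R\pi_R=J^d$. Let $\Gamma_R$ be the product of its gaps and $\sigma_R^2=|\Gamma_R|$. Write
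$$\varphi_R=\bigotimes_a\varphi_{I_a}=\mathbf 1_{\Gamma_R}+\chi_R.$$
The sets $\Gamma_{R'}$, $R'\supseteq R$, and the support of $\chi_R$ are pairwise disjoint. Furthermore,
$$\|\chi_R\|_{\ell^2}\lesssim b^{-1/2}\sigma_R,\qquad\sigma_R\lesssim b^{-1/2}\sigma_{R'}\ \ (R'\supsetneq R),\qquad J^{4dJ}\lesssim\sigma_R\le b^{dJ}.\tag{15}$$

***The test function.*** Put $\zeta(y)=\frac12(\cos y-e^{-1/2})$ and $\eta(y)=\int_0^y\zeta=\frac12(\sin y-e^{-1/2}y)$. For an array $x$, define
$$y_R=\frac{\langle x,\mathbf 1_{\Gamma_R}\rangle}{\sigma_R},\qquad v_R=\frac{\langle x,\chi_R\rangle}{\sigma_R},\qquad\zeta_R=\zeta(y_R).$$
Let $R_r(t)$ be the cell of shape $r$ containing $t$, and let $h_r(t)=\prod_a\varepsilon_{a,r_a}$. Let $M_t(U)$ be the polynomial (9) with the weights $B_r=\zeta_{R_r(t)}h_r(t)$, and put $M_t=M_t(\mathcal V)$.

Group the nonempty matchings by their coordinatewise maximum $r$. In such a matching, each level $r_a$ occurs in exactly one edge. The corresponding monomial is thus $h_r(t)$ times a function of $R_r(t)$. Hence
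$$M_t=1+\sum_rh_r(t)\,\Psi_{R_r(t)},\qquad\Psi_R=A_R\,\zeta_R+A_R'.\tag{16}$$
Here $A_R$ and $A'_R$ are multilinear polynomials in the variables $\zeta_{R'}$ with $R'\supsetneq R$. This dependence on coarser cells only is the reason for using matchings. The constant term of $A_R$ is $s$. Each of the polynomials $A_R/s$ and $A'_R$ has at most $(1+J^{d-1})^J\le J^{dJ}$ monomials, with coefficients bounded by one.

Suppose now that $x=G$. For fixed $t$, the weights $B_r$ are independent, centred and bounded by one. Proposition 6 gives $\mathbb E|M_t(U)|\le2$ for all $U$. By inclusion–exclusion, $h_r(t)\Psi_{R_r(t)}$ is a signed sum of $2^d$ such polynomials, obtained by keeping the first $r_a$ or $r_a-1$ vertices in coordinate $a$. Therefore $\mathbb E|\Psi_R|\le2^{d+1}$.

If a centred variable $\zeta$ is independent of $(P,P')$, then $\mathbb E|P'|\le\mathbb E|P\zeta+P'|$ by Jensen's inequality, and hence $\mathbb E|P|\,\mathbb E|\zeta|\le2\,\mathbb E|P\zeta+P'|$. Apply this first to $\zeta_R$ and then to $\zeta_{R'}$. With $\partial_{R'}=\partial/\partial\zeta_{R'}$, we obtain
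$$\mathbb E\big[|A_R|+|A'_R|+|\partial_{R'}A_R|+|\partial_{R'}A'_R|\big]\lesssim1\qquad\text{for }x=G.\tag{17}$$

***The statistic and its mean.*** Define
$$T:=\sum_R\pi_RT_R,\qquad T_R:=\sigma_R\big(A_R\,\eta(y_R)+A'_R\,y_R+\Psi_R\,v_R\big).$$
For either of the arrays $X$ and $G$, the variables $v_R$ and $y_{R'}$, $R'\supseteq R$, are independent and centred. Thus
$$\mathbb ET_R=\tfrac12\,\sigma_R\,\mathbb EA_R\ \mathbb E\sin y_R,$$
which vanishes for $G$. For $X$, the finite fourth moment gives
$$\mathbb Ee^{\mathrm iy_R}=\exp\Big(-\frac12-\frac{\mathrm i\kappa}{6\sigma_R}+O_\nu(\sigma_R^{-2})\Big).$$
In particular, $\mathbb E\zeta_{R'}=O_\nu(\sigma_{R'}^{-2})$. By (15) and the bound on the number of monomials, $\mathbb EA_R=s(1+o(1))$ as $J\to\infty$, uniformly in $R$. We conclude that
$$\mathbb ET(G)=0,\qquad\mathbb ET(X)=-(1+o(1))\,\frac{\kappa\,sJ^d}{12\sqrt e}.\tag{18}$$

***Increments of the statistic.*** Let $x$ and $g$ be any two arrays. Put $D=\mathcal I(x-g)$, and suppose that $\delta:=\max|D|\le J^{d+1}$. By the definition of $\varphi_R$,
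$$\langle x-g,\varphi_R\rangle=2^d\,\mathbb E_t[h_r(t)D(t)\mid R].\tag{19}$$
Hence the pairings of $x-g$ with $\varphi_R$, with the indicator of the box $\Gamma_R$, and with $\chi_R$ are all $\lesssim\delta$ in absolute value.

Regard $T_R$ as a function of $v_R$ and of the at most $J^d$ variables $y_{R'}$, $R'\supseteq R$, and expand it at $g$. We have
$$\frac{\partial T_R}{\partial y_R}=\sigma_R\big(\Psi_R+A_R\zeta'(y_R)v_R\big),\qquad\frac{\partial T_R}{\partial v_R}=\sigma_R\Psi_R .$$
These two variables contribute $\Psi_R\langle x-g,\varphi_R\rangle+O(\delta|A_Rv_R|)$ to the linear term.

Put $\lambda_R=1+|y_R|+|v_R|$, evaluated at $g$. A variable $y_{R'}$ with $R'\supsetneq R$ changes by $O(\delta/\sigma_{R'})$. By (15), its contribution is at most a constant times
$$\delta\,b^{-1/2}\lambda_R\big(|\partial_{R'}A_R|+|\partial_{R'}A'_R|\big).$$

Each variable changes by $O(\delta/\sigma_R)=o(1)$. Along the segment from $g$ to $x$, all second derivatives of $T_R$ are $\lesssim\sigma_RJ^{dJ}\lambda_R$. By (15), the Taylor remainder is therefore
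$$\lesssim J^{dJ+2d}\,\delta^2\sigma_R^{-1}\lambda_R\lesssim\delta\,b^{-1/2}\lambda_R.$$
Altogether,
$$\big|T_R(x)-T_R(g)-\Psi_R(g)\langle x-g,\varphi_R\rangle\big|\lesssim\delta\,\Theta_R(g),$$
where
$$\Theta_R:=|A_Rv_R|+b^{-1/2}\lambda_R\Big(1+\sum_{R'\supsetneq R}\big(|\partial_{R'}A_R|+|\partial_{R'}A'_R|\big)\Big).$$
By (16) and (19),
$$\sum_R\pi_R\Psi_R(g)\langle x-g,\varphi_R\rangle=2^d\,\mathbb E_t\big[(M_t(g)-1)D(t)\big].$$
We arrive at the deterministic inequality
$$|T(x)-T(g)|\lesssim\delta\,L(g),\qquad L:=1+\mathbb E_t|M_t|+\sum_R\pi_R\Theta_R.\tag{20}$$

For $g=G$, the pair $(y_R,v_R)$ is independent of $A_R$, $A'_R$ and their derivatives. Also, $\mathbb E|v_R|\lesssim b^{-1/2}$ by (15). Thus (17) gives $\mathbb E\Theta_R\lesssim J^db^{-1/2}$. With Proposition 6 and $b=J^{4d}$, this yields
$$\mathbb EL(G)\lesssim1+J^{2d}b^{-1/2}\lesssim1.\tag{21}$$

***Averaging over disjoint cubes.*** The side length $b^{2J}$ and the $L^2$ norms of $T(X)$, $T(G)$ and $L(G)$ are all at most $J^{C_dJ}$. Take
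$$J=\lfloor c_0\log n/\log\log n\rfloor,$$
with $c_0=c_0(d)$ so small that $J^{C_dJ}\le n^{1/4}$. Since $d\ge2$, the cube $\Lambda$ contains $\gtrsim n^{3/2}$ disjoint cubes of side $b^{2J}$. Let $\bar T$ and $\bar L$ be the averages of the translates of $T$ and $L$ over these cubes.

By Chebyshev's inequality, each of $\bar T(X)$, $\bar T(G)$ and $\bar L(G)$ lies within distance one of its mean, except with probability $\lesssim1/n$. Each of these events concerns only one of the two arrays, so the bound holds for every coupling.

On the intersection of the three events, there are two cases. If $\Delta_n>J^d$, then $\Delta_n\ge|\kappa|sJ^d$ for large $n$, because $s\to0$. Otherwise, (20) applies on every small cube with $\delta\le2^d\Delta_n\le J^{d+1}$. Together with (18) and (21), it gives
$$\frac{|\kappa|\,sJ^d}{21}-2\le|\bar T(X)-\bar T(G)|\lesssim\Delta_n .$$
In both cases, for $n\ge n_0(d,\nu)$,
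$$\Delta_n\gtrsim|\kappa|\,sJ^d\gtrsim|\kappa|\,\frac{J^{(d+1)/2}}{\sqrt{\log J}}\gtrsim|\kappa|\,\frac{(\log n)^{(d+1)/2}}{(\log\log n)^{(d+2)/2}}.\qquad∎$$
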